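\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\hM}{\widehat M}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Bernstein problem over convex domains]{The Bernstein problem for minimal graphs with free boundary over convex domains}
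\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every minimal graph with free boundary over a smooth convex domain of $\R^n$ is flat if $n\le3$. For every $n\ge4$ this fails, even on convex domains arbitrarily close to a half-space. No growth assumption is made. The flatness theorem holds on complete manifolds of nonnegative sectional curvature with convex or empty boundary. In particular, entire minimal graphs over complete $3$-manifolds of nonnegative sectional curvature are totally geodesic. The proof rests on a nonlinear form of the stability inequality, which controls the distance from the graph to its cut locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be the closure of a smooth convex domain in $\R^n$, $n\ge2$. More generally, throughout the paper $M^n$ is a connected, complete, noncompact Riemannian manifold of nonnegative sectional curvature, whose boundary is smooth and convex, or empty. We consider smooth solutions of
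\begin{equation}\label{MSE}
\cM u:=\dv\Big(\frac{Du}{\sqrt{1+|Du|^2}}\Big)=0\quad\text{in }M,\qquad \langle Du,\n\rangle=0\quad\text{on }\p M,
\end{equation}
where $\n$ is the outer unit normal. The graph $\Si$ of $u$ is then a minimal hypersurface of $M\times\R$ meeting $\p M\times\R$ at a right angle. By the splitting theorem, $M=\R^k\times M'$, where $M'$ contains no line. If $z$ denotes the projection to $\R^k$, the functions $a\cdot z+b$ solve \eqref{MSE}, and we call them \emph{affine}. The Bernstein problem asks whether there are other solutions.

For $M=\R^n$ there are none if $n\le7$, by the work of Bernstein, De Giorgi, Almgren and Simons, while Bombieri--De Giorgi--Giusti \cite{BDG} found one for $n=8$. See \cite{Giusti} for this history. In every dimension, a solution with a one-sided linear bound is affine \cite{BDM,Moser}. Reflection gives the same answers for a half-space.

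Boundary versions of the problem have been studied intensively. For linear Dirichlet data on a convex domain, Edelen--Wang \cite{EW} proved a Bernstein theorem with no restriction on the dimension. For a half-space and a constant contact angle $\theta$, Wang--Wei--Zhang \cite{WWZ} proved Liouville theorems under growth assumptions, and anisotropic results followed in \cite{WWXZ1,WWXZ2}. Edelen--Li--Zhu \cite{ELZ} reduced the half-space Bernstein problem to the classification of minimizing capillary cones. For all angles, this classification is known for cones of dimension at most four \cite{CEL,WZ}. For \eqref{MSE} on a general domain, flatness for $n\le6$ is asserted in \cite[Theorem B.1]{WWZ}. We shall see that the true threshold is lower, already for convex domains.

On manifolds without boundary, the Bernstein theorem holds over surfaces of nonnegative curvature \cite{Ros}. In higher dimensions, positive solutions are constant if the Ricci curvature is nonnegative \cite{Ding,CMMR}. Solutions with a one-sided linear bound are affine if the sectional curvature is nonnegative \cite[Corollary 10]{CGMR}. Without a growth assumption on $u$, Ding--Jost--Xin \cite{DJX} obtained a Liouville theorem under Euclidean volume growth, quadratic curvature decay and a lower bound for the non-radial Ricci curvature. They also constructed nonconstant solutions on rotationally symmetric manifolds of dimension at least four. To our knowledge, the three-dimensional case has remained open.

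We determine the critical dimension. Fix $o\in M$, and let $B_r$ be the ball of radius $r$ about $o$ in $M$.

\begin{theorem}[Bernstein-type theorem]\label{Thm:B}
Let $u$ solve \eqref{MSE}.
\begin{enumerate}
\item[(i)] If $n\le3$, then $u$ is affine. The same holds for any $n$, provided that
\begin{equation}\label{cubic}
\liminf_{r\to\infty}\frac{\log|B_r|}{\log r}\le3 .
\end{equation}
\item[(ii)] For every $n$ there is $\delta(n)>0$ such that $u$ is constant if
\[
\limsup_{r\to\infty}\frac{\diam\{x:\dist(x,o)=r\}}{r}\le\delta(n).
\]
\end{enumerate}
\end{theorem}

Fix a smooth, even, convex function $\psi:\R\to\R$ with $\psi(r)=|r|$ for $|r|\ge1$, and put
\begin{equation}\label{Omega}
\Om_\ep=\{(x',x_4)\in\R^3\times\R:\ x_4>\ep\psi(|x'|)\}.
\end{equation}

\begin{theorem}[Counterexample]\label{Thm:C}
For every sufficiently small $\ep>0$, problem \eqref{MSE} has a smooth non-affine solution on $\overline{\Om_\ep}$. Consequently there are non-affine solutions on the convex domain $\Om_\ep\times\R^{n-4}$ for every $n\ge4$.
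\end{theorem}

\begin{corollary}
The Bernstein theorem for \eqref{MSE} holds on all smooth convex domains of $\R^n$ if and only if $n\le3$.
\end{corollary}

One step in the proof of Theorem \ref{Thm:B} is the following result, valid in all dimensions. For $\p M=\emptyset$ it goes back to \cite{CGMR}.

\begin{theorem}[Liouville-type theorem]\label{Thm:L}
If $u$ solves \eqref{MSE} and $\liminf_{r\to\infty}r^{-1}\sup_{B_r}u<\infty$, then $u$ is affine.
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item Theorem \ref{Thm:B} makes no assumption on curvature decay or on noncollapsing at infinity. Part (ii) applies in every dimension to convex domains whose recession cone is sufficiently narrow, for example to paraboloids.
\item Theorem \ref{Thm:C} shows that \cite[Theorem B.1]{WWZ} cannot hold as stated. The curvature estimate behind it has a constant depending on the domain, and the rescaled domains $R^{-1}\Om$ need not have uniformly bounded curvature. The half-space theorems of \cite{WWZ} are not affected.
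\item We treat only the right contact angle. For $\theta\ne\frac\pi2$, the half-space is the only smooth convex domain with nonempty boundary that carries an affine solution. The half-space problem for general $\theta$ in dimensions six and seven is not settled here. Nor do we know whether sectional curvature can be replaced by Ricci curvature in Theorem \ref{Thm:B}.
\end{itemize}
\end{remark}

We now describe the proofs. The classical route to a Bernstein theorem passes through tangent cones at infinity. Here the limiting container may be singular or collapsed, so we work on $\Si$ itself. Let $\tau(X)$ be the length for which the upward normal geodesic from $X\in\Si$ stays in the container and minimizes the distance to $\Si$. We prove
\begin{equation}\label{intro-key}
\int_\Si\Big(\phi-\frac32\tau\Big)_+\le\int_{\{0<d<\phi\}}|D\phi|^2
\end{equation}
for compactly supported $\phi\ge0$ with $|D\phi|\le\frac12$, where $d$ is the signed distance to $\Si$.

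If $|Du|$ is unbounded, a gradient estimate shows that $\Si$ crosses very tall cylinders. Under \eqref{cubic} we can insert a logarithmic cut-off in the horizontal variables into \eqref{intro-key}. This produces two large, almost antipodal balls in $M$, on which $u$ has opposite signs. Hence $M$ splits, and $\Si$ is trapped in a thin slab. A tilt estimate, uniform in the geometry of $M$, then shows that $\Si$ is flat.

Comparing a minimizing surface with its equidistant surfaces is an idea from the splitting theorems of Anderson--Rodr\'iguez \cite{AR} and Liu \cite{Liu}. The tilt estimate uses Schoen's inequality \cite{SS} and Bellettini's iteration \cite{Bel}, and the Sobolev inequality it needs is obtained by Brendle's method \cite{Bre}. The threshold has a local counterpart in the work of Leonardi--Vianello: minimizing surfaces avoid the vertices of convex sets in $\R^3$ \cite{LV1}, whereas axial hyperplanes of wide circular cones are stable from dimension four on \cite{LV2}. The example in Theorem \ref{Thm:C} is a limit of normalized solutions on bounded domains, following the scheme of Simon \cite{Simon}; compare also \cite{DJX}.

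\medskip
\noindent\emph{Organization.} Section \ref{Sec2} collects the geometric background. Section \ref{Sec3} contains the gradient and tilt estimates, and Section \ref{Sec4} the inequality \eqref{intro-key} with its consequences. Theorems \ref{Thm:L} and \ref{Thm:B} are proved in Section \ref{Sec5}, and Theorem \ref{Thm:C} in Section \ref{Sec6}. The Sobolev inequality is proved in Appendix \ref{App}.

\section{Preliminaries}\label{Sec2}

\subsection{Notations}
We write $\hM=M\times\R$, with points $X=(x,t)$. Balls in $M$ are denoted by $B_r(x)$ and balls in $\hM$ by $\BB_r(X)$. The symbol $D$ refers to $M$ or $\hM$, while $\na$ and $\Delta$ refer to $\Si$. Convexity means $\II(\xi,\xi)=\langle D_\xi\n,\xi\rangle\ge0$. Until Section \ref{Sec6}, the positive constants $c,C$ depend only on $n$.

The following standard facts hold for both $M$ and $\hM$. These are Alexandrov spaces of nonnegative curvature; see \cite{CG,BBI}.
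\begin{enumerate}
\item[(M1)] A shortest path issuing from an interior point is a geodesic. It can meet the boundary only at its endpoint, and then $\langle\dot\gamma,\n\rangle>0$ there. This follows from the concavity of the distance to the boundary.
\item[(M2)] The Bishop--Gromov, Hessian and Toponogov comparison theorems hold.
\item[(M3)] The splitting theorem holds. In $M=\R^k\times M'$, each $e\in\R^k\times\R$ defines a parallel vector field on $\hM$ that is tangent to the boundary. It is the gradient of $\ell_e=e\cdot(z,t)$.
\item[(M4)] Balls satisfy the scale-invariant Neumann--Poincar\'e inequality. Hence Moser's weak Harnack inequality holds on all balls for uniformly elliptic operators in divergence form with conormal boundary condition \cite{Sturm}.
\end{enumerate}
We normalize $z(o)=0$ and $u(o)=0$, and put $O=(o,0)\in\Si$.

\subsection{Minimal graphs with free boundary}
Set
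\[
W=\sqrt{1+|Du|^2},\qquad \nu=\frac{(-Du,1)}W,\qquad v=\frac1W,\qquad q=|A|^2+\mathrm{Ric}(\nu,\nu)\ge|A|^2,
\]
where $A$ is the second fundamental form of $\Si$. The outer conormal of $\p\Si$ is $\n$.

\begin{lemma}\label{Lem:Jacobi}
For $e\in\R^k\times\R$, the function $\ell_e$ is harmonic on $\Si$ with $\p_\n\ell_e=0$, and $\sigma=\langle\nu,e\rangle$ satisfies
\begin{equation}\label{Jacobi}
\Delta\sigma+q\sigma=0\quad\text{on }\Si,\qquad \p_\n\sigma=\II(\nu,\nu)\,\sigma\quad\text{on }\p\Si .
\end{equation}
In particular \eqref{Jacobi} holds for $v$. Moreover, for every compactly supported Lipschitz function $\phi$ on $\Si$,
\begin{equation}\label{stab}
\int_\Si q\phi^2\le\int_\Si|\na\phi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The interior equations are standard, since $e$ is parallel. Along $\p\Si$ the field $e^\top=e-\sigma\nu$ is tangent to $\p\Si$, and $\II(e,\cdot)=0$. Differentiating $\langle\nu,\n\rangle=0$ gives
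\[
\p_\n\sigma=\langle D_{e^\top}\nu,\n\rangle=-\II(\nu,e^\top)=\II(\nu,\nu)\sigma .
\]
To get \eqref{stab}, multiply the equation for $v$ by $\phi^2/v$ and integrate by parts. The boundary term has the favourable sign.
\end{proof}

Test functions on $\Si$ are never required to vanish on $\p\Si$. The next lemma is proved in Appendix \ref{App}.

\begin{lemma}[Sobolev inequality]\label{Lem:Sob}
Let $X_0=(x_0,t_0)\in\Si$ and $V=|B_R(x_0)|$. If $f\ge0$ is Lipschitz with compact support in $\Si\cap\BB_R(X_0)$, then
\[
\Big(\int_\Si f^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le CV^{-\frac1n}\int_\Si\big(R|\na f|+f\big).
\]
\end{lemma}

\begin{lemma}[Area bounds]\label{Lem:area}
For every $x\in M$, every interval $I$ and every $X_0=(x_0,t_0)\in\Si$,
\[
|\Si\cap(B_R(x)\times I)|\le C\Big(1+\frac{|I|}R\Big)|B_R(x)|,\qquad |\Si\cap\BB_R(X_0)|\ge c\,|B_R(x_0)| .
\]
\end{lemma}

\begin{proof}
Let $I=[a,b]$. Test \eqref{MSE} with $\zeta\min\{(u-a)_+,b-a\}$, where $\zeta$ is a standard cut-off for $B_R(x)\subset B_{2R}(x)$. This gives
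\[
\int_{\{u\in I\}}\zeta\,\frac{|Du|^2}W\le|I|\int|D\zeta| .
\]
The upper bound follows from $W\le1+|Du|^2/W$ and volume doubling.

Let $m(r)=|\Si\cap\BB_r(X_0)|$. Lemma \ref{Lem:Sob} gives $m^{1-1/n}\le CV^{-1/n}(Rm'+m)$ for almost every $r<R$. Either $m(R)\ge(2C)^{-n}V$, or the last term can be absorbed. In the latter case $(m^{1/n})'\ge cV^{1/n}/R$, and we integrate over $(0,R)$.
\end{proof}

\subsection{Almost antipodal points}

\begin{lemma}\label{Lem:split}
Let $s_j\to\infty$ and $\ep_j\to0$, with $\ep_j>0$. Let $y_j^\pm\in M$ satisfy
\[
\dist(y_j^\pm,o)\le(1+\ep_j)s_j,\qquad \dist(y_j^+,y_j^-)\ge2(1-\ep_j)s_j .
\]
Put $R_j=s_j\max\{\ep_j,s_j^{-1}\}^{1/2}$. Then $k\ge1$, and there is a unit vector $a\in\R^k$ such that, along a subsequence,
\[
\dist(x,y_j^\pm)\le s_j\mp a\cdot z(x)+o(R_j)\quad\text{uniformly for }x\in B_{R_j}.
\]
\end{lemma}

\begin{proof}
Write $y_j^\pm=(z_j^\pm,w_j^\pm)$ and $o=(0,o')$. After passing to a subsequence,
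\[
\frac{z_j^\pm}{s_j}\to a_\pm,\qquad \frac{\dist(w_j^\pm,o')}{s_j}\to b_\pm,\qquad \frac{\dist(w_j^+,w_j^-)}{s_j}\to b\le b_++b_- .
\]
The vectors $(a_+,b_+)$ and $(a_-,-b_-)$ have length at most one, and
\[
4\le|a_+-a_-|^2+b^2\le|(a_+,b_+)-(a_-,-b_-)|^2 .
\]
They are therefore opposite unit vectors, and $b=2b_+=2b_-$.

If $b>0$, the comparison angle at $o'$ of the triangle $w_j^+o'w_j^-$ tends to $\pi$. By the monotonicity of comparison angles, the segments from $o'$ to $w_j^\pm$ subconverge to a line in $M'$, which is impossible. Thus $b_\pm=0$, and $a=a_+=-a_-$ is a unit vector.

Note that $R_j\to\infty$, $R_j=o(s_j)$ and $\ep_js_j=o(R_j)$. For $x\in B_{R_j}$ we obtain
\[
\dist(x,y_j^\pm)^2\le|z_j^\pm-z(x)|^2+\big(\dist(w_j^\pm,o')+R_j\big)^2\le s_j^2\mp2s_j\,a\cdot z(x)+o(s_jR_j).
\]
Taking square roots proves the lemma.
\end{proof}

\section{Gradient and tilt estimates}\label{Sec3}

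\subsection{Gradient estimate}
Convexity of the boundary allows us to use Korevaar's argument \cite{Kor86} up to $\p M$.

\begin{proposition}\label{Prop:grad}
Let $u$ solve \eqref{MSE} in a neighbourhood of $\overline{B_R(x_0)}$, and put $h=R+\sup_{B_R(x_0)}u-u(x_0)$. Then $W(x_0)\le\exp(Ch^2/R^2)$.
\end{proposition}

\begin{proof}
By continuity we may assume that $x_0$ is an interior point. Subtract a constant so that $\sup_{B_R(x_0)}u=0$. With $r=\dist(\cdot,x_0)$, define on $\Si$
\[
\varphi=1+\frac t{2h}-\frac{r^2}{R^2},\qquad \zeta=e^{K\varphi}-1,\qquad K=\frac{17nh^2}{R^2}.
\]
Then $\varphi\le1$, $\varphi(x_0)\ge\frac12$, and $\varphi\le0$ where $r=R$. So $\zeta W$ has a positive maximum over $B_R(x_0)$.

On $\p\Si$ we have $\p_\n W\le0$ by \eqref{Jacobi}, and $\p_\n t=0$. By (M1), $r$ strictly decreases to first order in the direction $-\n$. The maximum is therefore attained at an interior point. By Calabi's trick we may treat $r^2$ as smooth there.

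Since $\Delta W-2|\na W|^2/W=qW\ge0$, at the maximum point we have $\Delta\zeta\le0$. Using Hessian comparison, this gives
\[
K|\na\varphi|^2\le-\Delta\varphi\le\frac{2n}{R^2}.
\]
On the other hand, $|\na t|^2=1-v^2$ and $|\langle\na t,\na r^2\rangle|\le2Rv$, so that
\[
|\na\varphi|^2\ge\frac{1-v^2}{4h^2}-\frac{2v}{hR}.
\]
If $v\le R/(32h)$, the right side exceeds $1/(8h^2)$, a contradiction. Thus $W\le32h/R$ at the maximum point, and $(e^{K/2}-1)W(x_0)\le32(h/R)(e^K-1)$.
\end{proof}

Applying this to $\pm u$ and letting $R\to\infty$ along a sequence, we obtain the following alternative.

\begin{corollary}\label{Cor:alt}
Either $\sup_M|Du|<\infty$, or
\begin{equation}\label{super}
\lim_{R\to\infty}\frac1R\sup_{B_R}u=+\infty\qquad\text{and}\qquad\lim_{R\to\infty}\frac1R\inf_{B_R}u=-\infty .
\end{equation}
\end{corollary}

\subsection{Tilt estimate}

\begin{proposition}\label{Prop:tilt}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $e\in\R^k\times\R$ be a unit vector, and suppose that $|\ell_e|\le\delta R$ on $\Si\cap\BB_{2R}(O)$ for some $0<\delta\le\delta_0$. Then
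\[
g:=\sqrt{1-\langle\nu,e\rangle^2}\le C\delta\quad\text{on }\Si\cap\BB_{R/2}(O).
\]
\end{proposition}

\begin{proof}
Put $V=|B_R|$ and $\sigma=\langle\nu,e\rangle$. All balls are centred at $O$. Since $g=|\na\ell_e|$, the Caccioppoli inequality for $\ell_e$ and Lemma \ref{Lem:area} give
\begin{equation}\label{L2}
\int_{\Si\cap\BB_R}g^2\le C\delta^2V .
\end{equation}

\noindent{\bf Step 1. An energy inequality on superlevel sets.}
As $A$ is trace-free, $|\na\sigma|^2=|Ae^\top|^2\le\frac{n-1}n|A|^2g^2$. By \eqref{Jacobi}, on $\{g>0\}$ we have
\[
g\Delta g+qg^2=q-\frac{|\na\sigma|^2}{g^2}\ge\frac qn,\qquad |\na g|^2\le q,\qquad g\,\p_\n g=-\II(\nu,\nu)\sigma^2\le0 .
\]
Let $0<\lambda\le\frac1{2n}$. Insert $(g-\lambda)_+\phi$ into \eqref{stab} and integrate by parts. This yields
\[
\int_\Si(g-\lambda)_+\phi^2\big(\Delta g+q(g-\lambda)\big)\le\int_\Si(g-\lambda)_+^2|\na\phi|^2 .
\]
Since $g\le1$, we have $\Delta g+q(g-\lambda)\ge q\big(\frac1{ng}-\lambda\big)\ge\frac q{2ng}$. Hence, for $\lambda'>\lambda$,
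\begin{equation}\label{energy}
\int_{\{g>\lambda'\}}|\na g|^2\phi^2\le\frac{2n\lambda'}{\lambda'-\lambda}\int_\Si(g-\lambda)_+^2|\na\phi|^2 .
\end{equation}

\noindent{\bf Step 2. Iteration.}
Fix $0<\kappa\le\frac1{2n}$, and set
\[
\lambda_j=\kappa(1-2^{-j-1}),\qquad r_j=\frac R2(1+2^{-j}),\qquad S_j=\frac1V\int_{\Si\cap\BB_{r_j}}(g-\lambda_j)_+^2 .
\]
Let $\phi_j$ be a cut-off for $\BB_{r_{j+1}}\subset\BB_{r_j}$ with $|\na\phi_j|\le2^{j+3}/R$, and let $w=(g-\lambda_{j+1})_+\phi_j$. By \eqref{energy} and Chebyshev's inequality,
\[
\int_\Si w^2\le VS_j,\qquad R^2\int_\Si|\na w|^2\le C8^jVS_j,\qquad |\{w>0\}|\le C4^j\kappa^{-2}VS_j .
\]
H\"older's inequality and Lemma \ref{Lem:Sob}, applied to $w^2$, now give
\[
VS_{j+1}\le\Big(\int_\Si w^{\frac{2n}{n-1}}\Big)^{\frac{n-1}n}|\{w>0\}|^{\frac1n}\le C8^j\kappa^{-\frac2n}VS_j^{1+\frac1n}.
\]
Therefore $S_j\to0$ provided $S_0\le c\kappa^2$, and then $g\le\kappa$ on $\Si\cap\BB_{R/2}$. By \eqref{L2} we may take $\kappa=C\delta$ if $\delta_0$ is small.
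\end{proof}

\begin{corollary}\label{Cor:flat}
Suppose that $\sup_{\Si\cap\BB_{R_j}(O)}|\ell_e|=o(R_j)$ for a unit vector $e\in\R^k\times\R$ and a sequence $R_j\to\infty$. Then $\nu\equiv\pm e$, and $u$ is affine.
\end{corollary}

\section{A nonlinear stability inequality}\label{Sec4}

Let $U=\{t>u(x)\}$, and let $d=\dist(\cdot,\Si)$ on $U$. For $X\in\Si\setminus\p\Si$, put $\gamma_X(s)=\exp_X(s\nu)$. Let $\tau(X)\in(0,\infty]$ be the supremum of those $s$ for which $\gamma_X([0,s])$ lies in the interior of $\hM$ and $d(\gamma_X(s))=s$.

A point of $\Si$ nearest to an interior point of $U$ cannot lie on $\p\Si$. Indeed, $-\n$ is tangent to $\Si$ there, and by (M1) moving in this direction decreases the distance. Hence $(X,s)\mapsto\gamma_X(s)$, with $0<s<\tau(X)$, parametrizes $U$ up to a null set. Since $\Si$ is minimal and $\mathrm{Ric}\ge0$, the Heintze--Karcher comparison \cite{HK} shows that the Jacobian $J$ of this map satisfies
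\begin{equation}\label{HK}
0<J\le1 .
\end{equation}

\begin{proposition}\label{Prop:key}
Let $\phi\ge0$ be a compactly supported Lipschitz function on $\hM$ with $|D\phi|\le\frac12$. Then
\[
\int_\Si\Big(\phi-\frac32\tau\Big)_+\le\int_{U\cap\{d<\phi\}}|D\phi|^2 .
\]
\end{proposition}

\begin{proof}
Extend $\nu$ to $\hM$ independently of $t$. By \eqref{MSE} it is divergence-free and tangent to $\p\hM$. With $\chi=(\phi-d)_+$, the divergence theorem gives
\[
\int_\Si\phi=-\int_U\langle D\chi,\nu\rangle\le\int_U|D\chi| .
\]
Write $\p_s$ for the derivative along $\gamma_X$. Almost everywhere on $\{d<\phi\}$ we have $-\p_s\chi=1-\p_s\phi\ge\frac12$. The component of $D\chi$ orthogonal to $Dd$ has length at most $|D\phi|$. Hence
\[
|D\chi|\le-\p_s\chi+|D\phi|^2\quad\text{on }\{d<\phi\}.
\]
Because $-\p_s\chi\ge0$, we may use \eqref{HK} to obtain
\[
\int_U(-\p_s\chi)\le\int_\Si\int_0^{\tau(X)}(-\p_s\chi)\,ds\le\int_\Si\Big[\phi-\Big(\phi-\frac32\tau\Big)_+\Big].
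\]
In the last step we used $\chi(\gamma_X(s))\ge(\phi(X)-\frac32s)_+$. The three displayed inequalities prove the proposition.
\end{proof}

We use this inequality to find large balls on which $u$ has a sign. Observe that if $\tau(X)>s$ and $\gamma_X(s)=(y,t_0)$, then $\BB_s((y,t_0))\subset U$. Consequently
\begin{equation}\label{ball}
u<t_0\quad\text{on }B_s(y).
\end{equation}

\begin{proposition}\label{Prop:balls}
Assume \eqref{super}.
\begin{enumerate}
\item[(i)] Suppose that \eqref{cubic} holds, and let $L\ge2$. There are arbitrarily large $s$ and points $y^\pm\in M$ such that
\[
\dist(y^\pm,o)\le\Big(1+\frac2L\Big)s,\qquad \pm u>s\quad\text{on }B_s(y^\pm).
\]
\item[(ii)] There is $c_n>0$ such that, for every large $R$, we have $u<0$ on $B_{c_nR}(y)$ for some $y\in B_{3R}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (i) in three steps. The constant $\Lambda\ge e^{12}$ will be chosen in terms of $n$ and $L$.

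\noindent{\bf Step 1. Choice of the scale.}
We claim that there are arbitrarily large $s$ with
\begin{equation}\label{scale}
|B_r|\le2e\,(r/s)^3|B_s|\quad\text{for }s\le r\le\Lambda s .
\end{equation}
Let $f(r)=|B_r|\,r^{-3-1/\log\Lambda}$. By \eqref{cubic}, $\liminf_{r\to\infty}f(r)=0$. If the claim fails, then for every large $s$ there is $r\in[s,\Lambda s]$ with $f(r)>2f(s)$. This produces radii $r_i\uparrow\infty$ with $r_{i+1}\le\Lambda r_i$ and $f(r_i)\to\infty$. Since $f\ge\Lambda^{-4}f(r_i)$ on $[r_i,r_{i+1}]$, we get $f\to\infty$, a contradiction.

Put $R=s/L$ and $T=\Lambda^2s$. By \eqref{super}, if $s$ is large, $u$ takes every value of $[-2T,2T]$ on $B_R$.

\noindent{\bf Step 2. The cut-off function.}
Let $\phi(x,t)=3s\,\zeta(\dist(x,o))\,\vartheta(t)$. Here $\zeta=1$ on $[0,s]$,
\[
\zeta(r)=1-\frac{\log(r/s)}{\log\Lambda}\quad\text{on }[s,\Lambda s],
\]
and $\zeta=0$ beyond $\Lambda s$. The function $\vartheta$ equals $1$ on $[-2T,2T]$, vanishes outside $[-3T,3T]$, and is linear in between. Then $|D\phi|\le\frac12$.

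For $s\le r\le\Lambda s$, \eqref{HK}, Lemma \ref{Lem:area} and \eqref{scale} give
\begin{align*}
\big|U\cap\{d<3s\}\cap(B_r\times[-3T,3T])\big|&\le3s\,\big|\Si\cap(B_{4r}\times[-4T,4T])\big|\\
&\le Cs\,\frac Tr|B_r|\le C\,\frac{r^2}{s^2}\,T|B_s| .
\end{align*}
We sum the horizontal part of $|D\phi|^2$ over dyadic annuli, and use $r=\Lambda s$ for the vertical part. The result is
\begin{equation}\label{upper}
\int_{U\cap\{d<\phi\}}|D\phi|^2\le C\Big(\frac1{\log\Lambda}+\frac{\Lambda^2s^2}{T^2}\Big)T|B_s|\le\frac{C}{\log\Lambda}\,T|B_s| .
\end{equation}

\noindent{\bf Step 3. A long normal segment.}
Let $\Si'=\Si\cap(B_{2R}\times[-2T,-T])$. On this set $\phi=3s$. By Step 1, the cylinder $B_{2R}\times[-2T,-T]$ contains at least $T/(4R)$ disjoint balls of radius $R$ centred on $\Si\cap(B_R\times\R)$. Lemma \ref{Lem:area} and volume comparison give
\[
|\Si'|\ge c\,\frac TR|B_R|\ge cL^{1-n}\,\frac Ts|B_s| .
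\]
If $\tau\le s$ on $\Si'\setminus\p\Si$, then Proposition \ref{Prop:key} and \eqref{upper} imply $cL^{1-n}\le C/\log\Lambda$. This is false for large $\Lambda=\Lambda(n,L)$.

So $\tau(X)>s$ for some $X\in\Si'$. The point $\gamma_X(s)=(y^-,t_0)$ satisfies $\dist(y^-,o)\le2R+s$ and $t_0\le-T+s\le-s$. By \eqref{ball}, $u<-s$ on $B_s(y^-)$. The same argument for $-u$, with the same $s$, gives $y^+$. This proves (i).

For (ii), let $s=c_nR$ and $\phi=3s\zeta\vartheta$. Now $\zeta$ is a linear cut-off for $B_{2R}\subset B_{3R}$, and $\vartheta$ is a linear cut-off for $[-4R,4R]\subset[-6R,6R]$. For small $c_n$ we have $|D\phi|\le\frac12$, and as above
\[
\int_{U\cap\{d<\phi\}}|D\phi|^2\le Cc_n^2\,s|B_R| .
\]
For large $R$, the graph passes through $B_R\times\{-3R\}$. So $\Si'=\Si\cap(B_{2R}\times[-4R,-2R])$ has area at least $c|B_R|$. If $c_n$ is small, Proposition \ref{Prop:key} yields $X\in\Si'$ with $\tau(X)>s$, and \eqref{ball} finishes the proof.
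\end{proof}

\section{Liouville-type and Bernstein-type theorems}\label{Sec5}

\begin{proof}[Proof of Theorem \ref{Thm:L}]
By Corollary \ref{Cor:alt}, $m=\sup_M|Du|$ is finite. We may assume $m>0$. The induced metric of $\Si$ is then uniformly equivalent to that of $M$. By \eqref{Jacobi}, $v-\inf v$ is a bounded nonnegative supersolution of the Neumann problem on $\Si$. By (M4), its average over $B_R$ tends to zero as $R\to\infty$.

Consider the vector field and the function
\[
Z=\frac{\sqrt{1+m^2}}m\,\frac{Du}W,\qquad F=m-\langle Du,Z\rangle .
\]
Then $|Z|\le1$ and $F\ge0$. Moreover, $F$ is a continuous function of $v$ that vanishes at $\inf v$. So the average of $F$ over $B_R$ also tends to zero.

The field $Z$ is divergence-free and tangent to $\p M$, so its flow $\Phi_\tau$ is complete and preserves volume. For fixed $\ep\in(0,1)$, volume comparison gives
\[
\int_{B_{\ep s}}\int_{-s}^sF(\Phi_\tau x)\,d\tau\,dx\le2s\int_{B_{2s}}F=o\big(s|B_{\ep s}|\big)\quad\text{as }s\to\infty .
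\]
For large $s$, choose $x\in B_{\ep s}$ for which the inner integral is at most $m\ep s$. The points $y^\pm=\Phi_{\pm s}x$ then satisfy
\[
\dist(y^\pm,o)\le(1+\ep)s,\qquad \pm u(y^\pm)\ge m(1-2\ep)s .
\]
Since $u$ is $m$-Lipschitz, $\dist(y^+,y^-)\ge2(1-2\ep)s$.

Let $\ep\to0$ and $s\to\infty$ along suitable sequences, and apply Lemma \ref{Lem:split}. On $B_{R_j}$ we find
\[
\pm u(x)\ge\pm u(y_j^\pm)-m\dist(x,y_j^\pm)\ge\pm m\,a\cdot z(x)-o(R_j).
\]
Thus $|u-m\,a\cdot z|=o(R_j)$ on $B_{R_j}$, and Corollary \ref{Cor:flat} shows that $u$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
By Corollary \ref{Cor:alt} and Theorem \ref{Thm:L}, either $u$ is affine or \eqref{super} holds. We exclude \eqref{super}.

(i) Volume comparison gives \eqref{cubic} when $n\le3$. Apply Proposition \ref{Prop:balls}(i) with $L=j$. We obtain $s_j\to\infty$ and points $y_j^\pm$ with $\dist(y_j^\pm,o)\le(1+2/j)s_j$ and $\pm u>s_j$ on $B_{s_j}(y_j^\pm)$. These two balls are disjoint, so $\dist(y_j^+,y_j^-)\ge2s_j$, and Lemma \ref{Lem:split} applies.

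If $(x,t)\in\Si\cap\BB_{R_j}(O)$, then $|u(x)|<s_j$, so $x$ lies in neither ball. Hence
\[
s_j\le\dist(x,y_j^\pm)\le s_j\mp a\cdot z(x)+o(R_j).
\]
This means $|a\cdot z|\le o(R_j)$ on $\Si\cap\BB_{R_j}(O)$. Corollary \ref{Cor:flat} gives $\nu\equiv\pm(a,0)$, which contradicts $v>0$.

(ii) Take $\delta(n)=c_n/4$, and let $y$ be given by Proposition \ref{Prop:balls}(ii). Since $u(o)=0$, the number $r=\dist(y,o)$ lies in $[c_nR,3R]$. For large $R$, the sphere $\{\dist(\cdot,o)=r\}$ has diameter less than $c_nR$, so $u<0$ on it. The maximum principle and Hopf's lemma give $u(o)<0$, a contradiction. Thus $u$ is affine. The hypothesis also excludes lines in $M$, so $u$ is constant.
\end{proof}

\section{A non-affine solution in dimension four}\label{Sec6}

In this section $\Om=\Om_\ep$ is given by \eqref{Omega}, with $0<\ep<1$. Balls $B_r$ are Euclidean balls about the origin, and $\rho=\sqrt{1+|x|^2}$. Outside $B_2$ the domain agrees with the cone $\mathcal C=\{x_4>\ep|x'|\}$. The outer normal is a positive multiple of $(\ep\psi'(|x'|)x'/|x'|,-1)$. Hence on $\p\Om$
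\begin{equation}\label{normal}
0\le\frac{\n_1}{x_1}\le\frac{C_\psi\ep}\rho\ \ (x_1>0),\qquad \n_4\le-\frac1{\sqrt2},\qquad -\ep\le x\cdot\n\le0 .
\end{equation}
Moreover, $x\cdot\n=0$ where $\rho\ge2$. Since $\Om$ contains no line, its only affine solutions are constants.

\subsection{A barrier}
For $\ell\ge1$ and $t\ge0$, define
\[
Y=(x,t+\ell),\qquad \vartheta=|Y|+30(t+\ell),\qquad \xi=\rho+\frac{x_4}{10},\qquad G_\ell=\vartheta^{1/2}\xi^{-1/10}.
\]
On $\overline\Om\times[0,\infty)$ we have $|Y|\le\vartheta\le31|Y|$, $\rho\le\xi\le1.1\rho$ and $\rho\le|Y|$. In particular,
\begin{equation}\label{Glow}
G_\ell\ge\tfrac12|Y|^{2/5}.
\end{equation}

\begin{lemma}\label{Lem:barrier}
The following holds if $\ep$ is small, depending only on $\psi$. Let $u\ge0$ be smooth near a point $\bar x\in\overline\Om$, with $\p_\n u=0$ on $\p\Om$. Suppose that $0<\bar x_1\le\ell/50$ and $\cM u(\bar x)\le0$. Then $x_1/G_\ell(x,u(x))$ does not have a local maximum at $\bar x$.
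\end{lemma}

\begin{proof}
Write $G=G_\ell$, and regard $x_1/G$ as a function on the graph $\Si$. At a boundary point, \eqref{normal} gives
\[
\p_\n\log\frac{x_1}G=\frac{\n_1}{x_1}-\frac{x\cdot\n}{2\vartheta|Y|}+\frac1{10\xi}\Big(\frac{x\cdot\n}\rho+\frac{\n_4}{10}\Big)\le\frac1\rho\Big((C_\psi+1)\ep-\frac1{160}\Big)<0
\]
for small $\ep$. So there is no boundary maximum.

Suppose that $\bar x$ is an interior maximum, with value $m>0$. At this point
\[
|\na x_1|=x_1|\na\log G|\le\frac{31x_1}{2\ell}+\frac{0.11\,x_1}\rho<\frac12 .
\]
Since $\nu_5^2\le1-\nu_1^2=|\na x_1|^2$, it follows that $|\na t|\ge\sqrt3/2$.

Let $\Delta^0f$ denote the trace of $D^2f$ over the tangent space of $\Si$. Then
\[
\Delta^0\vartheta\le\frac4{|Y|},\quad |\na\vartheta|\ge15\sqrt3-1>24,\quad \Delta^0\xi=\frac{4-|\na t|^2-|\na\rho|^2}\rho\ge\frac2\rho,\quad |\na\xi|\le1.1 .
\]
The cross term in $\Delta^0G/G$ satisfies
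\[
\tfrac1{10}|\langle\na\log\vartheta,\na\log\xi\rangle|\le\tfrac18|\na\log\vartheta|^2+\tfrac1{50}|\na\log\xi|^2 .
\]
Therefore
\[
\frac{\Delta^0G}G\le\frac1{2\vartheta}\Big(\Delta^0\vartheta-\frac{|\na\vartheta|^2}{4\vartheta}\Big)-\frac1{10\xi}\Big(\Delta^0\xi-1.3\,\frac{|\na\xi|^2}\xi\Big)<0,
\]
because $24^2>16\cdot31$ and $1.3\cdot1.21<2$.

The function $F=x_1-mG$ has a local maximum on $\Si$, so $DF$ is parallel to $\nu$. As $\p_tF<0$, we have $\langle DF,\nu\rangle<0$. Thus
\[
\Delta F=-m\Delta^0G+\cM u\,\langle DF,\nu\rangle>0,
\]
a contradiction.
\end{proof}

From now on $\ep$ is fixed as in Lemma \ref{Lem:barrier}, and constants may depend on $\Om$.

\subsection{Minimizing sets in one half of the domain}
We use the standard theory of sets that locally minimize relative perimeter. It provides compactness and density estimates up to the boundary \cite{Giusti,DM}. In ambient dimension four, it also gives smoothness up to a smooth wall \cite{Gru} and smooth convergence of convergent sequences of minimizers \cite{GJ}.

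\begin{lemma}\label{Lem:P}
Let $P\subset\Om\cap\{x_1>0\}$ have positive measure and locally minimize the relative perimeter in $\Om$. Then $P\supset\Om\cap\{x_1>K\}$, up to a null set, for some $K>0$.
\end{lemma}

\begin{proof}
The set $S=\overline{\p P\cap\Om}$ is a nonempty smooth minimal hypersurface with free boundary, and $|S\cap B_r|\le Cr^3$. No component of $S$ is compact, because $x_4$ is harmonic on $S$ and $\p_\n x_4<0$ on $\p S$.

For almost every $r\ge2$ we have
\[
3|S\cap B_r|=\int_{S\cap\p B_r}|x^\top|+\int_{\p S\cap B_2}x\cdot\n .
\]
The last term does not depend on $r$. The usual derivation of the monotonicity formula therefore gives $\int_{S\setminus B_2}|x^\perp|^2|x|^{-5}<\infty$. Hence every sequence $r_i^{-1}S$ with $r_i\to\infty$ subconverges to a nonempty free boundary minimal cone in $\overline{\mathcal C}$. The convergence is smooth and of multiplicity one away from the origin.

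On the two-dimensional link $\Gamma$ of this cone we have $x_1\ge0$ and $\Delta x_1=-2x_1$. Thus
\[
-2\int_\Gamma x_1=\int_{\p\Gamma}\n_1\ge0,
\]
so $x_1\equiv0$ on $\Gamma$. It follows that $r^{-1}S\to\overline{\mathcal C}\cap\{x_1=0\}$ and $r^{-1}P\to\mathcal C\cap\{x_1>0\}$ as $r\to\infty$.

On $S$ the function $x_1$ is nonnegative and harmonic, and $0\le\p_\n x_1\le Cx_1/\rho$ by \eqref{normal}. The rescaled annuli in $S$ converge smoothly to a connected flat one. So the Harnack inequality for the Robin problem gives
\[
\max_{S\cap\p B_r}x_1\le C\min_{S\cap\p B_r}x_1\quad\text{for all large }r .
\]
Since $\p_\n x_1\ge0$, the minimum principle and Hopf's lemma bound the right side by a constant times the value of $x_1$ at a fixed point of $S$. Hence $x_1\le K$ on $S$ for some $K$. The connected set $\Om\cap\{x_1>K\}$ misses $S$, and by the convergence of $r^{-1}P$ it lies in $P$.
\end{proof}

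\subsection{Proof of Theorem \ref{Thm:C}}
Fix $p=(1,0,0,2)\in\Om$.

\medskip
\noindent{\bf Step 1. Solutions on bounded domains.}
For $j\ge3$, choose a smooth bounded convex domain $\Om_j$ that is symmetric in $x_1$ and agrees with $\Om$ in $B_{j+2}$. Choose a smooth radial function $\kappa\ge0$ vanishing exactly on $\overline{B_j}$. For $T\ge0$, consider
\begin{equation}\label{approx}
\cM u=\kappa\,(u-Tx_1)\quad\text{in }\Om_j,\qquad \p_\n u=0\quad\text{on }\p\Om_j .
\end{equation}
Since $\kappa\ge0$ and $\kappa\not\equiv0$, the maximum principle has three consequences. Solutions are unique, the linearized problem is invertible, and $|u|\le T\max_{\overline{\Om_j}}|x_1|$. The right side of \eqref{approx} is nondecreasing in $u$, so the global gradient estimate and the higher estimates for the Neumann problem apply \cite{Kor88,Lie}.

By the continuity method, starting from $u=0$ at $T=0$, there is a smooth solution $u_T$ for each $T$, depending continuously on $T$. By uniqueness it is odd in $x_1$. By the maximum principle it is nonnegative where $x_1\ge0$.

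\medskip
\noindent{\bf Step 2. Normalization.}
We show that $u_T(p)=1$ for some $T$. Otherwise $0\le u_T(p)<1$ for all $T$. Take $\ell=50(j+1)$, and maximize $x_1/G_\ell(x,u_T(x))$ over the compact set
\[
\{x\in\overline\Om:\ x_1\ge0,\ |x|\le j+1,\ u_T(x)\le L\},
\]
where $L>1$. Evaluating at $p$, we see that the maximum is at least some $c_0>0$ independent of $T$ and $L$. Let $\bar x$ be a maximum point. By \eqref{Glow}, $\bar x_1\ge c_1:=c_0/2$. Again by \eqref{Glow}, we can fix $L$ so large that $u_T(\bar x)<L$. If $Tc_1>L$, then $\cM u_T(\bar x)\le0$, and Lemma \ref{Lem:barrier} forces $|\bar x|=j+1$.

It remains to exclude this for large $T$. Let $x_0\in\Om$ satisfy $|x_0|=j+1$ and $(x_0)_1\ge c_1/2$. Put
\[
r=\tfrac14\min\{c_1,1\},\qquad \beta(x)=\sqrt{r^2-|x-x_0|^2}.
\]
Let $\hat x$ minimize $u_T-\beta$ over $\overline\Om\cap\{|x-x_0|\le r\}$. It does not lie on the sphere $|x-x_0|=r$, where $\beta$ has infinite slope. It does not lie on $\p\Om$, where $\p_\n(u_T-\beta)>0$ by convexity. Hence $\cM u_T(\hat x)\ge-4/r$.

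On this ball, $\kappa$ has a positive lower bound and $x_1\ge c_1/4$. So \eqref{approx} gives
\[
u_T(x_0)\ge u_T(\hat x)\ge\tfrac14Tc_1-C',
\]
with $C'$ independent of $T$ and $x_0$. By continuity the same bound holds at $\bar x$. For large $T$ this contradicts $u_T(\bar x)<L$.

We denote by $u_j$ a solution of \eqref{approx} with $u_j(p)=1$. It solves \eqref{MSE} in $\overline\Om\cap B_j$.

\medskip
\noindent{\bf Step 3. The functions $u_j$ are locally uniformly bounded.}
Suppose not. By oddness, along a subsequence there are points $q_j\to q_\infty$ with $u_j(q_j)\to+\infty$.

The subgraph $E_j$ of $u_j$ is calibrated by its unit normal, so it minimizes the relative perimeter in $(\Om\cap B_j)\times\R$. Passing to a further subsequence, $E_j$ converges to a minimizer $E$ in $\Om\times\R$. The set $E$ is the subgraph of a function $u_\infty:\Om\to[-\infty,+\infty]$.

Let $P=\{u_\infty=+\infty\}$. The downward translates of $E$ converge to $P\times\R$, so $P$ is locally minimizing in $\Om$. Since $u_j\le0$ for $x_1\le0$, we have $P\subset\{x_1>0\}$. By the density estimates, $|E\cap\BB_1((q_\infty,t))|\ge c$ for every $t$. Thus $|P|>0$.

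Lemma \ref{Lem:P} gives $P\supset\Om\cap\{x_1>K\}$. The density estimates for the complements of $E_j$ then imply that $u_j\to+\infty$ locally uniformly on $\overline\Om\cap\{x_1\ge K+1\}$.

Take $\ell=50(K+1)$, and fix a large $L$. For large $j$ we have $x_1\le K+1$ on the part of the graph of $u_j$ where $x_1\ge0$ and $|Y|\le L$. By Lemma \ref{Lem:barrier}, the maximum of $x_1/G_\ell$ on this part is attained where $|Y|=L$. By \eqref{Glow},
\[
\frac1{G_\ell(p,1)}\le2(K+1)L^{-2/5}.
\]
This is false for large $L$.

\medskip
\noindent{\bf Step 4. Passage to the limit.}
By Step 3 and Proposition \ref{Prop:grad}, the gradients $Du_j$ are locally uniformly bounded on $\overline\Om$. Standard estimates for the conormal problem \cite{Lie} give a subsequence converging smoothly on compact subsets of $\overline\Om$ to a solution $u$ of \eqref{MSE}. The limit is odd in $x_1$ and $u(p)=1$. So it is not constant, and hence not affine.

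For $n>4$, extend $u$ to $\overline\Om\times\R^{n-4}$ independently of the additional variables. \qed

\appendix
\section{The Sobolev inequality}\label{App}

We prove Lemma \ref{Lem:Sob} by adapting \cite[Section 4]{Bre}. Two changes are needed. The target is a ball of fixed radius, and convexity is used to keep the contact points away from $\p\Si$.

We may assume that $f$ is smooth. Choose a compact smooth domain $\mathcal D\subset\Si\cap\BB_{2R}(X_0)$ containing a relative neighbourhood of $\operatorname{spt}f$. It is obtained by rounding the corners along $\p\Si$. Let $\eta$ be its outer conormal, and let $\Gamma$ be the closure of $\p\mathcal D\setminus\p\Si$. Choose a smooth $\chi:\p\mathcal D\to[0,1]$ equal to $1$ on $\Gamma$ and to $0$ on $\p\mathcal D\cap\operatorname{spt}f$.

Put $r=4R$. It suffices to prove, for smooth $f>0$ on $\mathcal D$, that
\begin{equation}\label{SobD}
\Big(\int_{\mathcal D}f^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le CRV^{-\frac1n}\mathcal N,\qquad \mathcal N:=\int_{\mathcal D}\Big(|\na f|+\frac nrf\Big)+\int_{\p\mathcal D}\chi f .
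\end{equation}
Indeed, we then apply \eqref{SobD} to $f+\delta$ and let $\delta\to0$. Treating the components separately, we may assume that $\mathcal D$ is connected. Multiplying $f$ by a constant, we may also assume that $\mathcal N=n\int_{\mathcal D}f^{n/(n-1)}$. Then the Neumann problem
\[
\dv(f\na w)=nf^{\frac n{n-1}}-\frac nrf-|\na f|\quad\text{in }\mathcal D,\qquad \p_\eta w=\chi\quad\text{on }\p\mathcal D
\]
has a solution $w\in C^{2,\alpha}(\mathcal D)$. Wherever $|\na w|\le1$, it satisfies
\[
\Delta w\le n\lambda,\qquad \lambda:=f^{\frac1{n-1}}-\frac1r .
\]

Let $Y\in\BB_R(X_0)$ be an interior point of $\hM$, and let $X$ minimize $w+\dist(\cdot,Y)^2/(2r)$ over $\mathcal D$. Note that $\dist(X,Y)<3R$. Let $\gamma$ be a unit speed shortest path from $Y$ to $X$. If $X\in\p\mathcal D$, the first variation in the direction $-\eta$ gives
\[
\chi(X)+\frac{\dist(X,Y)}r\langle\dot\gamma,\eta\rangle\le0 .
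\]
On $\Gamma$ this is impossible because $\chi=1$. On $\p\mathcal D\setminus\Gamma$ it is impossible by (M1), because $\eta=\n$ there. So $X$ is an interior point, and $Y=\Phi_r(X,\sigma)$, where
\[
\Phi_s(X,\sigma)=\exp_X\big(s(\na w+\sigma\nu)\big),\qquad |\na w|^2+\sigma^2<1 .
\]

The geodesic $s\mapsto\Phi_s(X,\sigma)$, $0\le s\le r$, stays in the interior of $\hM$. So the Jacobi field computation of \cite[Section 4]{Bre} applies along it without change, and we recall it. Let $\mathcal P(s)$ be the matrix of $D\Phi_s$ in a parallel frame. The second variation at the minimum shows that $\mathcal P(s)$ is invertible for $0<s<r$. The matrix $Q=\mathcal P'\mathcal P^{-1}$ is symmetric, and $Q'+Q^2\le0$ because the sectional curvature is nonnegative.

Let $Q_T$ be the trace of $Q$ over the directions initially tangent to $\Si$, and let $Q_N$ be the remaining diagonal entry. Then
\[
Q_T'+\frac{Q_T^2}n\le0,\qquad Q_N'+Q_N^2\le0 .
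\]
Since $\Si$ is minimal, $Q_T(0+)=\Delta w\le n\lambda$. Also $\det\mathcal P(s)/s\to1$ as $s\to0$. As $1+r\lambda>0$, comparison gives $Q_T\le n\lambda/(1+s\lambda)$ and $Q_N\le1/s$. Therefore
\[
|\det D\Phi_r|\le r(1+r\lambda)^n=r^{n+1}f^{\frac n{n-1}}
\]
at the contact points. The area formula now yields
\[
cRV\le|\BB_R(X_0)|\le2r^{n+1}\int_{\mathcal D}f^{\frac n{n-1}} .
\]
Together with the normalization of $f$, this is \eqref{SobD}. \qed

\begin{thebibliography}{99}

\bibitem{AR} M. Anderson and L. Rodr\'iguez, \emph{Minimal surfaces and 3-manifolds of non-negative Ricci curvature}, Math. Ann. 284 (1989).

\bibitem{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).

\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).

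\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969).

\bibitem{Bre} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BBI} D. Burago, Y. Burago and S. Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

\bibitem{CEL} O. Chodosh, N. Edelen and C. Li, \emph{Improved regularity for minimizing capillary hypersurfaces}, arXiv:2401.08028.

\bibitem{CGMR} G. Colombo, E. S. Gama, L. Mari and M. Rigoli, \emph{Nonnegative Ricci curvature and minimal graphs with linear growth}, Anal. PDE 17 (2024).

\bibitem{CMMR} G. Colombo, M. Magliaro, L. Mari and M. Rigoli, \emph{Bernstein and half-space properties for minimal graphs under Ricci lower bounds}, Int. Math. Res. Not. (2022).

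\bibitem{DM} G. De Philippis and F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. 216 (2015).

\bibitem{Ding} Q. Ding, \emph{Liouville-type theorems for minimal graphs over manifolds}, Anal. PDE 14 (2021).

\bibitem{DJX} Q. Ding, J. Jost and Y. L. Xin, \emph{Minimal graphic functions on manifolds of nonnegative Ricci curvature}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{ELZ} N. Edelen, C. Li and J. J. Zhu, \emph{A Bernstein-type theorem for capillary graphs in a half-space}, arXiv:2606.01715.

\bibitem{EW} N. Edelen and Z. Wang, \emph{A Bernstein-type theorem for minimal graphs over convex domains}, Ann. Inst. H. Poincar\'e C 39 (2022).

\bibitem{Giusti} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem{Gru} M. Gr\"uter, \emph{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. 58 (1987).

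\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986).

\bibitem{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{Kor86} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986).

\bibitem{Kor88} N. Korevaar, \emph{Maximum principle gradient estimates for the capillary problem}, Comm. Partial Differential Equations 13 (1988).

\bibitem{LV1} G. P. Leonardi and G. Vianello, \emph{A vertex-skipping property for almost-minimizers of the relative perimeter in convex sets}, preprint.

\bibitem{LV2} G. P. Leonardi and G. Vianello, \emph{Stability of axial free-boundary hyperplanes in circular cones}, preprint.

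\bibitem{Lie} G. M. Lieberman, \emph{Oblique derivative problems for elliptic equations}, World Scientific, 2013.

\bibitem{Liu} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem{Moser} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961).

\bibitem{Ros} H. Rosenberg, \emph{Minimal surfaces in $M^2\times\R$}, Illinois J. Math. 46 (2002).

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Simon} L. Simon, \emph{Entire solutions of the minimal surface equation}, J. Differential Geom. 30 (1989).

\bibitem{Sturm} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces III. The parabolic Harnack inequality}, J. Math. Pures Appl. 75 (1996).

\bibitem{WZ} Gaoming Wang and X. Zhang, \emph{Regularity of stable capillary minimal hypersurfaces}, arXiv:2605.20964.

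\bibitem{WWXZ1} Guofang Wang, W. Wei, C. Xia and X. Zhang, \emph{A half-space Liouville theorem for anisotropic minimal graph with free boundary}, arXiv:2601.15788.

\bibitem{WWXZ2} Guofang Wang, W. Wei, C. Xia and X. Zhang, \emph{Bernstein theorem for $3$-dimensional anisotropic minimal graphs with free boundary}, arXiv:2609.12630.

\bibitem{WWZ} Guofang Wang, W. Wei and X. Zhang, \emph{Half-space Liouville-type theorems for minimal graphs with capillary boundary}, arXiv:2506.03417. Theorem numbers refer to the arXiv version.

\end{thebibliography}

\end{document}
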